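\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
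\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title{Pointed Cohen-Lenstra moments with many local conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over a fixed large finite field, the classes of split places in the Picard groups of quadratic extensions of $\F_q(t)$ have the moments of independent uniform elements, and that local conditions do not change these moments. This is predicted by conjectures of Wood and Bhargava. The places may vary with the discriminant. If the discriminant has norm $X$, and $q$ is large in terms of $\epsilon$ and the moment, then the product of the norms of the places may be as large as $X^{1/\epsilon}$. At the same time the discriminant may be confined to one class to an arbitrary modulus of norm $X^{1-\epsilon}$. We show that both ranges are nearly best possible. The proof uses a stable homology theorem of Landesman and Levy and a new Lefschetz theorem for sheaves on configuration spaces.
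\end{abstract}

\maketitle

\section{Introduction}

Let $\ell$ be an odd prime. Cohen and Lenstra \cite{CL} model the Sylow $\ell$-subgroup of the class group of an imaginary quadratic field by a random group $B$, taken with probability $\mu_{CL}(B)$ proportional to $|\Aut(B)|^{-1}$. For a real quadratic field they divide $B$ by a random element. Over $\F_q(t)$ both the group and the element can be seen. If $\infty$ splits into $\infty_1,\infty_2$ in a hyperelliptic curve $C$, the class group is the quotient of $\Pic^0(C)$ by $\infty_1-\infty_2$.

Let $A$ be an abelian group of odd order and let $a\in A$. Wood \cite[Theorem 1.3]{Wood} studied the average number of surjections $\Pic^0(C)\ra A$ that send $\infty_1-\infty_2$ to $a$. She proved that its upper and lower limits in the genus both tend to $|A|^{-1}$ as $q\ra\infty$ with $(q(q-1),|A|)=1$. This is the value for a uniform element of a $\mu_{CL}$-random group. She conjectured that every split place gives a uniform element \cite[Conjecture 1.5]{Wood} and, following Bhargava, that prescribing finitely many completions does not change the distribution of the group \cite[Conjecture 1.4]{Wood}.

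In this paper we compute these pointed moments for fixed $q$, for many places at once, and under local conditions that grow with the genus almost as fast as is possible. We first describe the families.

Let $q$ be odd and $n$ even. We view polynomials of degree at most $n$ as elements of $V_n=H^0(\P^1,\O(n))$, and call $f\in V_n$ \emph{squarefree} if its divisor on $\P^1$ is reduced. Such an $f$ gives a curve $C_f:y^2=f$, whose function field $K_f$ has discriminant of norm $q^n$. We choose the following data:
\begin{itemize}
\item a squarefree $f_0\in V_n(\F_q)$;
\item an effective divisor $\m$ on $\P^1_{\F_q}$;
\item a finite set $S$ of places, such that any place of $S$ ramified in $K_{f_0}$ occurs in $\m$;
\item a subset $S^+=\{v_1,\dots,v_u\}$ of $S$ consisting of places split in $K_{f_0}$.
\end{itemize}
Let $\cE$ be the set of tuples $(f,w_1,\dots,w_u)$ in which $f\in V_n(\F_q)$ is squarefree, $f\equiv f_0\pmod{\m}$, the extensions $K_f$ and $K_{f_0}$ have isomorphic completions at every place of $S$, and $w_i$ is a place of $K_f$ above $v_i$. With $\iota$ the hyperelliptic involution, put $\delta_i=w_i-\iota w_i\in\Pic^0(C_f)$. For $a\in A^u$ we define the \emph{pointed moment}
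$$
M_\cE(A,a):=\frac{1}{|\cE|}\sum_{(f,w_1,\dots,w_u)\in\cE}\#\{\phi\in\Sur(\Pic^0(C_f),A)\ |\ \phi(\delta_i)=a_i\text{ for all }i\}.
$$
We write $\deg S$ for the sum of the degrees of the places in $S$, and
$$h:=n+1-\deg\m,$$
so that the residue class of $f_0$ has $q^h$ elements.

If $\m$ is the sum of the ramified places of $S$, we are averaging over all quadratic extensions with discriminant of norm $q^n$ and given completions at $S$. If $f_0$ is monic of degree $n$, $\m=\infty$ and $S=S^+=\{\infty\}$, we have the average in Wood's theorem. Larger multiples of $\infty$ in $\m$ confine $f$ to a short interval.

\begin{theorem}[Pointed moments with local conditions]\label{T:main}
Let $A$ be a finite abelian group of odd order. There are constants $C,\eta>0$, depending only on $A$, with the following property. For every odd prime power $q$ prime to $|A|$, all data as above with $h\geq C$, and every $a\in A^u$,
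$$
\Big|\,|A|^uM_\cE(A,a)-|(\wedge^2A)[q-1]|\,\Big|\leq C^{\,n+|S|+\deg S^+}\Big(1+\frac{\deg S}{n}\Big)^{n}q^{-\eta h}.
$$
\end{theorem}

Here $(\wedge^2A)[q-1]$ is the $(q-1)$-torsion subgroup, which is trivial when $(q-1,|A|)=1$. For a fixed field, the theorem gives the following.

\begin{corollary}[Fixed $q$]\label{C:fixed}
Given $A$ and $\epsilon>0$, there are $\alpha>0$ and $q_0$ such that the following holds for each odd $q\geq q_0$ prime to $|A|$. As $n\ra\infty$,
$$
M_\cE(A,a)=\frac{|(\wedge^2A)[q-1]|+O(q^{-\alpha n})}{|A|^u},
$$
uniformly over all $a$ and all data with
$$
\deg S^+\leq \alpha n\log q,\qquad \deg S\leq q^{\alpha}n,\qquad \deg\m\leq(1-\epsilon)n.
$$
\end{corollary}

In particular, one threshold $q_0(A)$ serves for every finite set of local conditions. One may also prescribe the completions at all places of norm at most $n/4$, and follow the classes of all those that split. This fixes $\#C_f(\F_{q^j})$ whenever $q^j\leq n/4$. The average of $\#\Pic^0(C_f)[\ell^i]$ then still tends to $i+1$, for $q$ prime to $\ell$ and large in terms of $\ell^i$. Wood predicted this for conditions on $\#C_f(\F_q)$ in \cite[Section 7]{Wood}.

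When $q$ grows, however slowly, we obtain the whole distribution.

\begin{corollary}[Distribution of the classes]\label{C:dist}
Fix an odd prime $\ell$, an integer $u\geq0$ and $\epsilon>0$. Take any sequence of data with $|S^+|=u$, $n\ra\infty$, $q\ra\infty$, $\ell\nmid q(q-1)$, $\deg S\leq n/\epsilon$ and $\deg\m\leq(1-\epsilon)n$. Then the $\ell$-part of $(\Pic^0(C_f),\delta_1,\dots,\delta_u)$ converges in distribution to a $\mu_{CL}$-random group with $u$ independent uniform elements.
\end{corollary}

The ranges for $h$ and for $\deg S^+$ in Corollary~\ref{C:fixed} are both within a factor $O(\log n)$ of the truth.

\begin{proposition}[Limits of the heuristics]\label{P:sharp}
Fix an odd $q$ and an odd prime $\ell\nmid q$, and let $A=\Z/\ell\Z$.
\begin{enumerate}
\item There is a sequence of $f_0$ with $n\ra\infty$ along which the moment tends to infinity, for $S=\emptyset$ and any $\m$ with $0\leq h\leq n/(2\log n)$.
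\item For all large $n$ and every $f_0$, there are a set $S=S^+$ of degree $O_q(n\log n)$ and an $a\in A^u$ with $M_\cE(A,a)=0$.
\end{enumerate}
\end{proposition}

We do not prove the conjectures of \cite{Wood} in full for any single $q$, because $q_0$ depends on $A$. Removing this dependence is open even when there are no local conditions (see \cite{Ell}).

The closest earlier work is that of Landesman and Levy. Building on the homological stability theorem of Ellenberg, Venkatesh, and Westerland \cite{EVW}, they computed the stable homology of the relevant Hurwitz spaces, and deduced the moments of class groups for large fixed $q$ as $f$ ranges over all monic squarefree polynomials \cite{LL1}. Ma \cite{Ma} has since improved the error term. The topological theorem of \cite{LL1} is also enough to remove the limit in $q$ from Wood's theorem. In \cite{LL2,LL3} they treat general groups and punctured curves, and we regard the case of fixed $S$ with no further congruence as within reach of those papers. What is new here is the uniformity in $S^+$, $S$ and $\m$. Over $\Q$, the case $A=\Z/3\Z$ is studied for one place in \cite[Theorem 1.6]{Wood} and for a fixed set of places by Klagsbrun \cite{Kla}.

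As in \cite{Wood}, we count points on a twisted Hurwitz scheme. We need two results on its cohomology. The first is a stable range that does not depend on the number of punctures or on rank one twists, which we deduce from \cite{LL1}. The second passes from the space of all polynomials to one residue class, which is a linear subspace of large codimension in very special position. The idea of comparing residue classes by vanishing cycles is due to Sawin, who used it for factorization functions in short intervals and in progressions to squarefree moduli \cite{Saw1,Saw2}. Our Theorem~\ref{T:lef} saves a smaller power than his results do, but it applies to every tame local system on configuration space and to every modulus. This includes moduli with multiplicities divisible by the characteristic, for which the monodromy at infinity is wild.

\subsection{Outline of the paper}
In Section~\ref{S:count}, we express the pointed moments as point counts and bound the Betti numbers that occur. In Section~\ref{S:top}, we compute the stable homology of Hurwitz spaces with punctures. In Section~\ref{S:lef}, we prove the Lefschetz theorem for residue classes. In Section~\ref{S:proof}, we prove Theorem~\ref{T:main} and its corollaries, and in Section~\ref{S:sharp} we prove Proposition~\ref{P:sharp}.

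\subsection{Notation}
We write $p$ for the characteristic of $\F_q$ and $k$ for $\bar\F_q$. We identify a place with its set of $k$-points, and write $x\in\m$ if $x$ is in the support of $\m$. Constants called $C$, $C_i$ or $\eta_i$ are positive and depend only on $A$. In Sections~\ref{S:count}--\ref{S:lef} and the proof of Theorem~\ref{T:main}, the letter $\ell$ denotes an auxiliary prime, different from $p$ and sufficiently large in terms of $A$ and $n$, and $\Lambda=\bar\F_\ell$.

\section{Counting pointed surjections}\label{S:count}

\subsection{The moduli spaces}
Let $L\subset V_n$ be the $h$-dimensional affine space of $f\equiv f_0\pmod\m$. Let $L^\circ\subset L$ be the open set where $f$ is squarefree and is nonzero at each point of $S$ at which $f_0$ is nonzero. For $v\in S$, the function
$$R_v(f):=\prod_{s\in v}(f/f_0)(s)$$
is invertible on $L^\circ$. Every $f$ occurring in $\cE$ lies in $L^\circ(\F_q)$. For $f\in L^\circ(\F_q)$, the completions of $K_f$ and $K_{f_0}$ at $v$ are isomorphic exactly when $R_v(f)$ is a square in $\F_q$.

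Let $Y\ra L^\circ$ be the finite \'etale cover, defined over $\F_q$, that parametrizes a point $P_s\in C_f$ above each geometric point $s$ of $S^+$, and a square root of $R_v(f)$ for each $v\in S\setminus S^+$. Over $k$ it is a torsor under an elementary abelian $2$-group of rank $\deg S^++|S\setminus S^+|$. The natural map $Y(\F_q)\ra\cE$ is surjective, with all fibers of size $2^{|S\setminus S^+|}$.

Let $J\ra Y$ be the Jacobian of $C_f$, with its sections $\delta_i=\sum_{s\in v_i}(P_s-\iota P_s)$. Put $N=|A|$. For a surjection $\phi:J[N]\ra A$, let $J_\phi=J/\ker\phi$. Multiplication by $N$ induces an isogeny $J_\phi\ra J$ with kernel $A$. Let $X\ra Y$ be the finite \'etale cover that parametrizes $\phi$ together with lifts of $\delta_1,\dots,\delta_u$ to $J_\phi$. The group $A^u$ acts on $X$ by translating the lifts.

\begin{proposition}\label{P:count}
We have
$$|A|^uM_\cE(A,a)=\frac{\#\{x\in X(k)\ |\ \Frob(x)=x+a\}}{\#Y(\F_q)}.$$
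\end{proposition}

\begin{proof}
Fix a point of $Y(\F_q)$. By Lang's theorem, $D\mapsto\Frob(D')-D'$, where $ND'=D$, is an isomorphism $J(\F_q)/N\ra J[N]/(\Frob-1)J[N]$. So the Frobenius invariant $\phi$ correspond to the surjections $\Pic^0(C_f)\ra A$. For such a $\phi$, Frobenius acts on the $|A|$ lifts of $\delta_i$ as translation by the image of $\delta_i$ in $A$.
\end{proof}

Fix a primitive $N$th root of unity in $k$, and let $e_i,e_i'$ be a symplectic basis of $J[N]$ for the Weil pairing. As in \cite{LST}, the element $\omega=\sum_i\phi(e_i)\wedge\phi(e_i')\in\wedge^2A$ is a locally constant function on $X_k$. We write $X_k=\coprod_\omega X^\omega$. Frobenius takes $X^\omega$ to $X^{\omega/q}$. Suppose that the genus is at least the rank of $A$. Then each $X^\omega$ surjects onto $Y_k$, since we may take the $\phi(e_i)$ to be generators of $A$ and solve for the $\phi(e_i')$.

\subsection{Betti numbers}

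\begin{proposition}\label{P:betti}
The total dimensions of $H^*_c(X_k,\Q_\ell)$ and $H^*_c(Y_k,\Q_\ell)$ are at most
$$\beta:=C_1^{\,n+|S|+\deg S^+}\Big(1+\frac{\deg S}{n}\Big)^n.$$
\end{proposition}

\begin{proof}
Since $Y$ is the case $A=0$ of $X$, we consider only $X$, and we work over $k$. We reduce to Euler characteristics by the method of Katz \cite{Katz}. Take a general flag of affine subspaces $L_0\subset\dots\subset L_h=L$, and let $X_j$ be the preimage of $L_j$. It is smooth and affine of dimension $j$. By Artin vanishing and the affine weak Lefschetz theorem \cite[Corollary 3.4.1]{KatzAff}, the group $H^i(X_j,X_{j-1})$ vanishes for $i\neq j$. So the total Betti number of $X$ is at most $2\sum_j|\chi(X_j)|$, and by duality the same holds with compact supports.

The Euler characteristic is multiplicative for torsors under groups of order prime to $p$ \cite{Ill81}. So, at the cost of a factor $|A|^u2^{\deg S^++|S|}$, we may forget everything in a point of $X_j$ except $(f,\phi)$. Next we apply M\"obius inversion over the subgroups of $A$, and inclusion-exclusion over the set of points of $S$ at which $f$ vanishes. That set has at most $n$ elements, so there are at most $\binom{n+\deg S}{n}\leq 3^n(1+\deg S/n)^n$ choices for it. It now suffices to prove the following. Fix integers $N_1,\dots,N_r$ prime to $p$. For every affine subspace $W\subset V_n$, the variety of $(f,x_1,\dots,x_r)$, with $f\in W$ squarefree and $x_i\in\Pic^0(C_f)[N_i]$, has $|\chi_c|\leq e^{O(n)}$.

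Let $H$ be the hyperelliptic class. We replace each $x_i$ by an effective divisor $D_i$ in the class $x_i+nH$. This is a projective bundle, so it multiplies $\chi_c$ by a positive integer. Fix $(2r+1)n+1$ points of $\P^1$. We stratify according to the first of them that is neither a root of $f$ nor in the image of any $D_i$, and we take that point to be $\infty$. Then $f$ is squarefree if and only if $\psi f+\psi'\,df/dt=1$ has a solution with $\deg\psi,\deg\psi'<n$, and the solution is unique. The divisor $D_i$ is given by an ideal of $k[t,y]/(y^2-f)$. This ideal is uniquely of the form $b_0\cdot(b_1,y-b_2)$, where $b_0,b_1$ are monic and
$$2\deg b_0+\deg b_1=2n,\qquad \deg b_2<\deg b_1,\qquad b_2^2-f=b_1b_3$$
for some polynomial $b_3$. We have $N_iD_i\sim N_inH$ if and only if the equations
$$
\gamma\Nm(\varphi)=(b_0^2b_1)^{N_i},\qquad b_0^{N_i}b_1^{j}(y-b_2)^{N_i-j}=\varphi\psi_j\quad(0\leq j\leq N_i)
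$$
have a solution with $\varphi\in H^0(C_f,N_inH)$, $\gamma\in k$ and $\psi_j\in k[t,y]/(y^2-f)$. The $\psi_j$ have degree $O(n)$, and the solution is unique if the first nonzero coefficient of $\varphi$ is $1$.

We stratify further by $\deg b_0$ and by the position of that coefficient, for each $i$. There are $n^{O(1)}$ strata. Each is the image, under a bijective morphism, of an affine variety cut out by $O(n)$ equations of bounded degree in $O(n)$ variables. Bijective morphisms preserve $\chi_c$. Finally, a variety cut out by $s$ equations of degree at most $d$ in $\A^m$ has total compactly supported Betti number at most $3(d+2)^{m+s}$ \cite[Theorem 12]{Katz}.
\end{proof}

\section{Hurwitz spaces with punctures}\label{S:top}

In this section and the next, $n$ is the number of moving branch points and need not be even.

\subsection{Group theory}
Let $G=A\rtimes\{\pm1\}$ and $c=G\setminus A$, and write $x^y=y^{-1}xy$. If a subgroup $G'$ meets $c$, then $c'=c\cap G'$ is a single conjugacy class of $G'$ and generates $G'$. The centralizer of $y\in c$ is $\{1,y\}$. It follows that
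\begin{equation}\label{E:mal}
y\in c'\text{ and }g\notin G'\quad\Longrightarrow\quad gyg^{-1}\notin G'.
\end{equation}
Let $\sM$ be the graded monoid with generators $[x]$ for $x\in c$ and relations $[x][y]=[y][x^y]$. Let $\Gamma(c')$ be the group with the same presentation on $c'$. The braid action on $c^m$ defines a covering space $\Hur_m$ of the space $\Conf_m(\C)$ of $m$-element subsets of $\C$. Its components are the elements of $\sM$ of degree $m$. We use the following known results.

\begin{theorem}\label{T:known}
There is a constant $C_2$ for which the following hold.
\begin{enumerate}
\item \textup{(Landesman and Levy \cite[Theorem 1.4.7]{LL1})} If $m\geq C_2(j+1)$, then for every component $Z$ of $\Hur_m$ the map $H_j(Z,\Q)\ra H_j(\Conf_m(\C),\Q)$ is an isomorphism.
\item \textup{(See \cite[Theorems 2.5 and 3.1]{WoodLift})} If $m\geq C_2$, the braid orbits of $m$-tuples in $c'$ that generate $G'$ map bijectively to the elements of degree $m$ in $\Gamma(c')$. The kernel of $\Gamma(c)\ra G\times\Z$ is a quotient of $H_2(G,\Z)=\wedge^2A$.
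\end{enumerate}
\end{theorem}

Since $\ell$ is large, (1) also holds with coefficients in $\Lambda$ for all $m\leq n$.

\subsection{Stable homology}
Fix punctures $s_1,\dots,s_d\in\C$, each declared to be \emph{plain}, \emph{marked} or \emph{ramified}. Let $d'$ be the number of ramified punctures, and assume that $n+d'$ is even. Let $\sX_A$ be the covering space of $\Conf_n(\C\setminus\{s_1,\dots,s_d\})$ that parametrizes the following objects: a connected $G$-cover of $\P^1(\C)$, branched exactly at the $n$ points and the ramified punctures with monodromy in $c$, together with a point above $\infty$ and above each marked puncture. We write $\sX_0$ for the case $A=0$. It is connected for $n\geq1$, because moving a branch point around a marked puncture changes the chosen point above it.

Let $T_j$ be a point, the set $G$ under right multiplication, or the set $c$ under conjugation, according as $s_j$ is plain, marked or ramified. We write the action as $w\mapsto w^g$. Put $|w|=w$ in the ramified case and $|w|=1$ otherwise. A fiber of $\sX_A$ is the set of $(x_1,\dots,x_n,w_1,\dots,w_d)\in c^n\times\prod_jT_j$ such that the $x_i$ and $|w_j|$ generate $G$ and have product $1$. Their product $\gamma$ in $\Gamma(c)$, with the trivial $|w_j|$ omitted, is locally constant. So $\sX_A=\coprod_\gamma\sX_A^\gamma$, where $\gamma$ runs over the elements of degree $n+d'$ with trivial image in $G$. There are at most $|\wedge^2A|$ of these.

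Given $\chi_1,\dots,\chi_d\in\Lambda^\times$, let $\chi$ be the rank one local system with monodromy $\chi_j$ when a point circles $s_j$, and trivial monodromy when two nearby points are exchanged.

\begin{proposition}\label{P:top}
There are constants $C_3,\eta_1$ such that the following hold for $n\geq C_3$ and $i\leq\eta_1n$, for all punctures and all $\chi$.
\begin{enumerate}
\item The map $H_i(\sX_A^\gamma,\chi)\ra H_i(\sX_0,\chi)$ is an isomorphism. In particular, each $\sX^\gamma_A$ is connected.
\item If some $\chi_j\neq1$, then $H_i(\Conf_n(\C\setminus\{s_1,\dots,s_d\}),\chi)=0$.
\end{enumerate}
\end{proposition}

This is a variant of the results on Hurwitz modules in \cite{LL3}. We give a direct proof in order to have the uniformity in $d$ and $\chi$. The stratification is of the kind used in \cite{EL}, the treatment of proper subgroups follows the idea of \cite{LL1,LL2}, and the last step is the computation of rack homology in \cite{EG}.

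\begin{proof}
\emph{Step 1: a spectral sequence.}
Let $W_j=\Lambda[T_j]$, with $[y]$ acting by $w\mapsto\chi_jw^y$. For a right $\Lambda[\sM]$-module $B$, let $K_j(B)$ be the complex with $B\otimes W_j\otimes\Lambda[c^m]$ in degree $m$. We let $[y]$ act on it diagonally, by conjugation on $c$. The differential is $\partial=\sum_{i=1}^m(-1)^i(d_i^0-d_i^1)$, where
\begin{align*}
d_i^0(b,w,x_1,\dots,x_m)&=\big((b,w,x_1,\dots,x_{i-1})[x_i],\,x_{i+1},\dots,x_m\big),\\
d_i^1(b,w,x_1,\dots,x_m)&=\big(b[g_ix_ig_i^{-1}],\,w,x_1,\dots,x_{i-1},x_{i+1},\dots,x_m\big),
\end{align*}
and $g_i=|w|x_1\cdots x_{i-1}$. The relations of $\sM$ show that $[y]$ commutes with each $d_i^0$ and $d_i^1$. So $K_j$ is an exact functor to complexes of $\Lambda[\sM]$-modules, and by taking total complexes we can form $K(B)=K_d\cdots K_1(B)$.

Arrange the punctures from left to right. Join them to infinity by disjoint rays that start to the right and then turn upwards, and compute monodromy along paths coming from below. Filter the configuration space by the number $m$ of points on the rays. The locus with exactly $m$ such points is a co-oriented submanifold of codimension $m$. Each of its components is homotopy equivalent to $\Conf_{n-m}(\C)$, with the free points placed on the far left. Consider the covering space with fiber the whole of $c^n\times\prod_jT_j$. By the Thom isomorphism, the spectral sequence of the filtration, with coefficients in $\chi$, has as $j$th row $E^1_{\bullet,j}$ the part of $K(\bigoplus_mH_j(\Hur_m,\Lambda))$ with $n$ points in all.

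Indeed, the first differential pushes one point off a ray, to either side, and moves it to the far left. From the lower side it passes in front of everything to its left, which gives $d_i^0$. From the upper side it first passes behind the earlier points of its ray and the puncture, which gives $d_i^1$.

The spectral sequence for $\sX_A^\gamma$ is the direct summand in which the labels generate $G$ and have product $\gamma$. From now on we consider only total degrees up to a small multiple of $n$, so that Theorem~\ref{T:known} applies to every term. By part (1) of that theorem, the $j$th row is $K(\Lambda[\sM])^\gamma\otimes H_j(\Conf_n(\C),\Lambda)$, where the superscript denotes this summand. Write $\bar K$ for $K$ in the case $A=0$. To prove (1), it suffices to show that $K(\Lambda[\sM])^\gamma\ra\bar K(\Lambda)$ is a quasi-isomorphism in our range, where $\Lambda$ is the trivial module.

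\emph{Step 2: a homotopy.}
Say that $B$ has \emph{type $G'$} if $[y]$ acts invertibly for $y\in c'$ and as zero for $y\in c\setminus c'$. Then $K_j(B)$ also has type $G'$. For $0\leq a\leq m$, define
$$
\sigma_a(b,w,x_1,\dots,x_m)=\frac1{|c'|}\sum_{y\in c'}\big((b,w,x_1,\dots,x_a)[y]^{-1},\,y,\,x_{a+1},\dots,x_m\big).
$$
For $e=0,1$ we have
\begin{equation}\label{E:htpy}
d_i^e\sigma_a=\sigma_{a-1}d_i^e\quad(i\leq a),\qquad d_{i+1}^e\sigma_a=\sigma_ad_i^e\quad(i>a),\qquad d^0_{a+1}\sigma_a=1.
\end{equation}
The first identity holds because $[y]$ commutes with $d_i^e$. For $e=0$, the second follows from $[y]^{-1}[x]=[x][y^x]^{-1}$ by reindexing the sum. For $e=1$, inserting $y$ replaces $g_i$ by $yg_i$, and we use $[y]^{-1}[yzy^{-1}]=[z][y]^{-1}$. In both cases the two sides vanish if the letter that leaves is not in $c'$.

Put $x_0=|w|$. Call a generator of $K_j(B)$ \emph{good} if $x_0,\dots,x_m$ all lie in $G'$, and \emph{bad} otherwise. For a bad generator, let $a$ be the least index with $x_a\notin G'$. If $a\geq1$, then $d_a^0$ and $d_a^1$ both kill the generator. So $K_j(B)$ is the direct sum of a good and a bad subcomplex, and every face map preserves the first bad letter. By \eqref{E:mal}, the map $d_{a+1}^1\sigma_a$ kills a bad generator. Thus by \eqref{E:htpy}, the map $(-1)^{a+1}\sigma_a$ is a contracting homotopy of the bad subcomplex.

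Now filter $\Lambda[\sM]$ by the order of the subgroup generated by a tuple. By Theorem~\ref{T:known}(2), in large degrees the associated graded module is the sum over $G'$ of the modules $\Lambda[\Gamma(c')]$ of type $G'$. If $G'\neq G$, then labels that generate $G$ must be bad on at least one ray, so these pieces contribute no homology. For $G'=G$, the coordinate in $\Gamma(c)$ is determined by $\gamma$ and the other labels, so this piece maps isomorphically to $K(\Lambda)$. It remains to show that $K(\Lambda)\ra\bar K(\Lambda)$ is a quasi-isomorphism.

\emph{Step 3: one ray.}
If all $[y]$ act on $B$ by the same invertible operator, then $K_j(B)\simeq B\otimes K_j(\Lambda)$. This applies to $B=\bar K_{j-1}\cdots\bar K_1(\Lambda)$, so by induction we may assume that $d=1$.

The complex $K_1(\Lambda)$ depends only on the module $W=W_1$, and we call it $R(W)$. It makes sense for any representation $W$ of $G$ twisted by a scalar. By \eqref{E:htpy} with $a=0$, the map $1-\theta$ is null-homotopic, where $\theta=|c|^{-1}\sum_y[y]^{-1}$ acts on $W$. On a summand of $W$ with no $A$-invariants we have $\theta=0$, so $R(W)\ra R(W_A)$ is a quasi-isomorphism. The coinvariants $W_A$ are a sum of lines, on each of which all $[y]$ act by one scalar. If the scalar is not $1$, then $R$ and its analog $\bar R$ for $A=0$ are both acyclic. On the trivial module we have $d_1^0=d_1^1$, so for $m\geq1$
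$$H_m(R(\Lambda))=H_{m-1}(R(\Lambda[c]))\simeq H_{m-1}(R(\Lambda)),$$
compatibly with the maps to $\bar R(\Lambda)$. Part (1) follows by induction on $m$.

For (2), take $A=0$ and all punctures plain. If $\chi_j\neq1$, we have just seen that $\bar K_j(\Lambda)$ is acyclic, and hence so is $\bar K(\Lambda)$.
\end{proof}

\section{A Lefschetz theorem for residue classes}\label{S:lef}

We work over $k$, and sheaves have coefficients in $\Lambda$. Let $\Sigma\subset\P^1(k)$ be a finite set containing $\infty$. Let $\Conf_n\subset\Sym^n\P^1$ be the space of reduced divisors disjoint from $\Sigma$, whose points we also view as monic polynomials. Let $P\ra\Conf_n$ be the ordered configuration space. By successively blowing up the intersections of the divisors $x_i=x_j$ and $x_i\in\Sigma$ in $(\P^1)^n$, we obtain a smooth compactification $\bar P$ of $P$ with normal crossings boundary (as in \cite{DCP}). We call a lisse sheaf on $\Conf_n$ \emph{tame} if its pullback to $P$ is tamely ramified along this boundary. A \emph{Kummer sheaf} is a tame rank one sheaf on $\Gm$.

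Let $\m=\sum_wm_ww$ be an effective divisor supported in $\Sigma$, with $\infty\in\m$, and put $h=n+1-\deg\m$. For a monic $r$ of degree $n$ with no zero on $\m$, let
$$L^\circ(r,\m):=\{f\in\Conf_n\ |\ f\equiv r \bmod\m\}.$$

\begin{theorem}[Vanishing on a residue class]\label{T:lef}
Let $\cF$ be a tame sheaf on $\Conf_n$, and let $\kappa\geq0$ be an integer with $h\geq12\kappa+28$. Suppose that
$$H^i_c\Big(\Conf_n,\ \cF\otimes\bigotimes_{v\in\m,\,v\neq\infty}\cL_v(f(v))\Big)=0\quad\text{for }i>2n-\kappa$$
for all Kummer sheaves $\cL_v$. Then $H^i_c(L^\circ(r,\m),\cF)=0$ for $i>2h-\kappa$ and every $r$.
\end{theorem}

\subsection{Tame sheaves near a divisor}
Let $T$ be a smooth variety, and let $t_0\in T(k)$ and $D_0\in\Sym^n\P^1(k)$. Let $B$ be the strict localization of $T\times\Sym^n\P^1$ at $(t_0,D_0)$, and let $B_0\subset B$ be the slice over $t_0$. Let $B^\circ$ and $B_0^\circ$ be the preimages of $\Conf_n$, and let $P_B$ and $\bar P_B$ be the pullbacks of $P$ and $\bar P$ to $B$. We define tame sheaves on $B^\circ$ using $P_B\subset\bar P_B$. By Abhyankar's lemma and properness, a sheaf is tame if and only if it is tamely ramified on every trait over $B$ whose generic point lifts to $P_B$.

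\begin{lemma}\label{L:rigid}
Restriction from $B^\circ$ to $B_0^\circ$ is fully faithful on tame sheaves. In particular, every tame sheaf on $B^\circ$ is the pullback of its restriction to $B_0^\circ$.
\end{lemma}

\begin{proof}
By passing to sheaves of homomorphisms, it suffices to show that $H^0(B^\circ,\cF)=H^0(B_0^\circ,\cF)$ for tame $\cF$. The slice $\bar P_{B_0}$ is transverse to the boundary. So by Abhyankar's lemma, the direct image of $\cF$ under $P_B\subset\bar P_B$ commutes with restriction to the slice. By proper base change, its sections over $\bar P_B$ and over $\bar P_{B_0}$ both equal its sections over the closed fiber. Now take $S_n$-invariants.
\end{proof}

At $x\in\P^1(k)$ we use the coordinate $z=t-x$, or $z=1/t$ if $x=\infty$. Let $(\O,\n)$ be a henselian local $k$-algebra with residue field $k$. A relative effective divisor $D$ on $\P^1_\O$ is the disjoint union of its germs $D_x$. We call germs $D_x$ and $\tilde D_x$ \emph{equivalent} if some $\gamma\in\O[z]$ maps one isomorphically onto the other, where $\gamma\equiv z \bmod\n$, and where $\gamma(0)=0$ if $x\in\Sigma$.

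\begin{lemma}\label{L:equiv}
Suppose that $D,\tilde D:\Spec\O\ra B_0$ have equivalent germs at every point. Then $B_0^\circ$ has the same preimage under both maps, and the two pullbacks of any tame sheaf are isomorphic.
\end{lemma}

\begin{proof}
Let $T$ be the affine space of tuples $(\gamma_x)_{x\in D_0}$ of polynomials of bounded degree, with $\gamma_x(0)=0$ for $x\in\Sigma$, and let $t_0$ be the identity. The map $B\ra B_0$ given by $(\gamma,D)\mapsto\sum_x\gamma_x(D_x)$ changes the discriminant, and the values at $\Sigma$, by units. It preserves tameness by the criterion with traits. Now apply Lemma~\ref{L:rigid}.
\end{proof}

We will meet germs $\lambda+z^mU=0$, where $m\geq1$, $\lambda\in\n$, and $U\in\O[z]_{(\n,z)}$ is nonzero modulo $\n$. Put
$$U^*:=mU+zU',$$
where $U'=dU/dz$. The next lemma is a form of Tougeron's implicit function theorem.

\begin{lemma}\label{L:toug}
If $\tilde U=U+(U^*)^2Z$ with $Z\equiv0\bmod\n$, then the germs $\lambda+z^m\tilde U=0$ and $\lambda+z^mU=0$ are equivalent, by a $\gamma$ with $\gamma(0)=0$.
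\end{lemma}

\begin{proof}
We have $(1+\theta)^mU(z+z\theta)=U+\theta U^*+\theta^2\Theta(z,\theta)$ with $\Theta$ regular at the origin. The ring of functions on the first germ is finite over $\O$ and local. In it, Hensel's lemma gives $\theta\equiv0\bmod\n$ with $\theta+\theta^2\Theta(z,U^*\theta)=Z$. Then $\gamma=z(1+U^*\theta)$ satisfies $\gamma^mU(\gamma)=z^m\tilde U$. So $\gamma$ maps the first germ to the second, and it is an isomorphism because it is the identity modulo $\n$.
\end{proof}

If $p\nmid m$ and $U(0)$ is a unit, then $U^*$ is a unit, and the germ has no moduli. If $p\mid m$, even the general germ has one modulus. In this case write $m=m'Q$, with $Q$ a power of $p$ and $p\nmid m'$. When $U(0)U'(0)$ is a unit, put
$$e(m):=m'(Q-1),\qquad I(U):=U(0)^{m+1}/U'(0)^m.$$
Let $\cL_\psi$ be a fixed nontrivial Artin-Schreier sheaf on $\A^1$.

\begin{lemma}\label{L:wild}
Let $D$ be a relative divisor of degree $n$ over $\O$, and let $E\subset\Sigma$. Suppose that for $w\in E$ the germ $D_w$ is $\sigma^e+z^{m_w}U_w=0$, where $\sigma\in\n$, $p\mid m_w$, the element $U_w(0)U_w'(0)$ is a unit, and $e_w:=e(m_w)$ divides $e$. Let $D'$ be the sum of the other germs. Then the pullback by $D$ of a tame sheaf has a filtration with graded pieces of the form
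\begin{equation}\label{E:piece}
D'^*\cF'\otimes\cL(\sigma)\otimes\cL_\psi\Big(\sum_{w\in E}a_wI(U_w)^{1/e_w}\sigma^{-e/e_w}\Big).
\end{equation}
Here $\cF'$ is tame, $\cL$ is a Kummer sheaf, and $a_w$ lies in a finite set $\Omega(m_w)\subset k$ depending only on $m_w$.
\end{lemma}

\begin{proof}
We first consider one $w$, and drop it from the notation. Let $\bar U$ be the reduction of $U$ modulo $\n$, and let $\alpha=U'(0)\bar U(0)/(U(0)\bar U'(0))$. Then $U$ agrees with $I(U)I(\bar U)^{-1}\alpha^m\bar U(\alpha z)$ both modulo $z^2$ and modulo $\n$. Also $U^*=zU'$ generates $(z)$. By Lemma~\ref{L:toug} and a rescaling of $z$, the germ is equivalent to
\begin{equation}\label{E:std}
\tau^{e(m)}+z^m\bar U(z)/I(\bar U)=0,\qquad\text{where }\tau=\sigma^{e/e(m)}I(U)^{-1/e(m)}.
\end{equation}

We find the splitting field of \eqref{E:std} over $k((\tau))$. Write $\bar U=W^{m'}$ in $k[[z]]$. The equation $W(z)(1-z\varepsilon)=b_0\varepsilon^Q$ can be solved, one coefficient at a time, for $b_0\in k^\times$ and $\varepsilon\in k[[z]]^\times$, starting from $\varepsilon(0)=W'(0)/W(0)$. With $\zeta=z\varepsilon$ we get
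$$z^m\bar U/I(\bar U)=b_1\big(\zeta^Q/(1-\zeta)\big)^{m'}$$
for a constant $b_1$. The quantity $I$ is homogeneous of degree one and is unchanged by a change of uniformizer, so $b_1=(m')^m$. Thus \eqref{E:std} factors into equations $\zeta^Q/(1-\zeta)=-(b\tau)^{Q-1}$, for $m'$ constants $b$ that depend only on $m$. Putting $\zeta=b\tau y$ gives $y^Q-y=-1/(b\tau)$. So the splitting field is abelian, and its characters are $\cL_\psi(a/\tau)$ for $a$ in a finite set $\Omega(m)$.

By Lemma~\ref{L:equiv} we may replace each $D_w$ by \eqref{E:std}, and we then treat the $\tau_w$ and $D'$ as independent variables. Pass to the compositum of the splitting field with a sufficiently ramified tame extension of $k((\tau_w))$, and let $\pi_w$ be a uniformizer of the corresponding henselian ring. The roots of each $D_w$ are now rational, so the pullback of our sheaf is tamely ramified along $\pi_w=0$. By Abhyankar's lemma and purity, it extends to a tame sheaf on $B^\circ$, where $T$ has coordinates $(\pi_w)$ and $D_0$ is the reduction of $D'$.

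By Lemma~\ref{L:rigid}, this sheaf is pulled back from a tame sheaf on $B_0^\circ$. The Galois group of our extension acts trivially on $B_0$. So by the same lemma, the descent datum is an action of this abelian group on the sheaf on $B_0^\circ$. Filter that sheaf so that the group acts on each graded piece through a character. Each character is a product of Kummer characters in the $\tau_w$ and characters $\cL_\psi(a_w/\tau_w)$, which gives \eqref{E:piece}.
\end{proof}

\subsection{Varying the residue class}
Let $v\in\Sigma$ with $r(v)\neq0$, and let $b(f)$ be the coefficient of $z^{m_v}$ in the expansion of $f/r$ at $v$. Put $T_v=\A^1$ if $m_v>0$, and $T_v=\Gm$ if $m_v=0$. The fibers of $b:L^\circ(r,\m)\ra T_v$ are spaces $L^\circ(r',\m+v)$.

\begin{proposition}\label{P:lisse}
Let $\cF$ be tame, let $\kappa\geq1$ with $h\geq12\kappa+16$, and let $i>2h-\kappa+1$.
\begin{enumerate}
\item If $r_\xi$ is a family of residues parametrized by a smooth curve $T$, then the sheaf on $T$ with stalks $H^i_c(L^\circ(r_\xi,\m),\cF)$ is lisse.
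\item If $\cG$ is a lisse sheaf on $T_v$, then $\dim H^i_c(L^\circ(r,\m),\cF\otimes(\mu b)^*\cG)$ is independent of $\mu\in k^\times$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (2), take $T=\Gm$, $r_\xi=r$ and $\mu=\xi^{-\max(m_v,1)}$. Let $M$ be a form with divisor $\m$, and let $\P^h$ have coordinates $(\lambda:g)$ with $g\in V_{h-1}$. The family of spaces $L^\circ(r_\xi,\m)$ is the open set of $\P^h\times T$ where the divisor of $\lambda r_\xi+Mg$ lies in $\Conf_n$. Let $\cK$ be the extension by zero of the sheaf in question. The complement of the open set is a divisor, so $\cK[h+1]$ is perverse.

Fix $\xi_0\in T(k)$ and write $r=r_{\xi_0}$. In case (2) we may assume that $\xi_0=1$, by translating $\cG$. We will show that the vanishing cycles $R\Phi\cK$ at $\xi_0$ are supported in dimension at most $h-\kappa$. Since $R\Phi\cK[h]$ is perverse \cite[Corollaire 4.6]{Ill94}, this gives $H^j(\P^h,R\Phi\cK)=0$ for $j>2h-\kappa$. The specialization map at every $\xi_0$ is then an isomorphism in degree $i$, which proves both parts.

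\emph{Step 1: good points.}
For a point $(\lambda:g)$, put $f=\lambda r+Mg$, and at each $w\in\m$ write $f/r=\lambda+z^{m_w}U_w$. So $U_w$ is $g$ times a fixed unit. If $\lambda=0$, let $E$ be the set of $w\in\m$ with $p\mid m_w$ and $U_w(0)U_w'(0)\neq0$. If $\lambda\neq0$, let $E=\emptyset$. Define a divisor $\Delta$, possibly with infinite multiplicities, as follows.
\begin{itemize}
\item A point $x\notin\m$ has multiplicity $\ord_xf$ if $x\in\Sigma$ or $\ord_xf\geq2$.
\item If $\lambda=0$, a point $w\in\m\setminus E$ has multiplicity $2\ord_wU_w^*$.
\item All other multiplicities are zero.
\end{itemize}
We call $(\lambda:g)$ \emph{good} if it satisfies the following two conditions.
\begin{enumerate}
\item[(a)] We have $\deg\Delta\leq4\kappa+3$.
\item[(b)] Let $E'\subset E$ be a nonempty set on which $e_w$ is constant, and let $a_w\in\Omega(m_w)$ be nonzero for $w\in E'$. Put $\alpha_w=a_wI(U_w)^{1/e_w}/g(w)$, for any choice of roots. Let $\Delta'$ be an effective divisor of degree at most $4\kappa+6$ disjoint from $E'$. Then, for all such choices, some $\dot g\in V_{h-1}$ vanishing on $\Delta'$ has $\sum_{w\in E'}\alpha_w\dot g(w)\neq0$.
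\end{enumerate}

\emph{Step 2: the points that are not good have codimension at least $\kappa$.}
We treat the loci $\lambda=1$ and $\lambda=0$ separately, each as a copy of $V_{h-1}$. Suppose that (a) fails. Cap the multiplicities of $\Delta$ at $4\kappa+4$, and then take its points one at a time until the degree reaches $4\kappa$. This gives $\Delta_1\leq\Delta$ with $4\kappa\leq\deg\Delta_1\leq8\kappa+4\leq h$. So the jets of $g$ along $\Delta_1$ are independent linear coordinates.

A point $x\notin\m$ of multiplicity $j$ in $\Delta_1$ imposes $j$ conditions on these jets, and it is free to move only if $j\geq2$. At a point $w\in\m$ of multiplicity $2j$, the coefficient of $z^s$ in $U_w$ vanishes for each $s<j$ with $p\nmid m_w+s$. For $j\geq2$ these are at least $j-\lceil j/3\rceil\geq j/2$ conditions. For $j=1$ we have the condition $U_w(0)=0$, because $w\notin E$. So the codimension is at least $\deg\Delta_1/4\geq\kappa$.

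For given $E'$ and $(a_w)$, the $g$ for which (b) fails form a constructible cone. Suppose that its closure has a component $Z$ of codimension less than $\kappa$. Let $g$ be the generic point of $Z$. Over an algebraic closure $K$ of $k(Z)$, we have elements $\alpha_w$ and a form $F$ defining $\Delta'$ such that
\begin{equation}\label{E:rel}
\sum_{w\in E'}\alpha_wF(w)\dot g(w)=0\quad\text{for all }\dot g\in V_{h-1-\deg F}.
\end{equation}
Evaluations at any $8\kappa+10$ points are independent on $V_{h-1-\deg F}$, and no coefficient in \eqref{E:rel} is zero. So $|E'|>8\kappa+10$, and we can choose $E''\subset E'$ of size $5\kappa+7$.

The subcone of $Z$ on which $U_w'(0)=0$ for all $w\in E''$ has codimension at most $6\kappa+6$ in $V_{h-1}$. Any $6\kappa+7$ of the linear forms $U_w(0),U_w'(0)$, for $w\in E'$, are independent. So the subcone has a $k$-point $g_1$ at which at most $6\kappa+6$ of these forms vanish. Take a valuation of $K$ centered at $g_1$, and scale $F$ to be integral with nonzero reduction.

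At most $\kappa-1$ points of $E''$ have $U_w(0)=0$ at $g_1$, and at most $4\kappa+6$ are roots of the reduction of $F$. For any other $w\in E''$, the coefficient $\alpha_wF(w)$ has negative valuation, and such a $w$ exists. On the other hand, at most $6\kappa+6$ coefficients have negative valuation. Divide \eqref{E:rel} by a coefficient of least valuation, and reduce. We obtain a nontrivial relation among at most $6\kappa+6$ evaluations, which is a contradiction.

\emph{Step 3: there are no vanishing cycles at a good point.}
By smooth base change we may work on the affine cone of $\P^h$, at a good point $(\lambda_0,g_0)$. If $\lambda_0=0$, we also substitute $\lambda=\sigma^e$, where $e$ is the least common multiple of the $e_w$ for $w\in E$. This is harmless, because $\ell\nmid e$ and so $\cK$ is a direct summand of the direct image of its pullback. Let $\O$ be the strict local ring of the total space at our point over $\xi_0$, and let $\varpi$ be a uniformizer of $T$ at $\xi_0$. Now $\lambda$, $g$, $f=\lambda r+Mg$ and the $U_w$ are defined over $\O$, and do not involve $\xi$.

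We look for $\tilde g\in V_{h-1}(\O)$ with $\tilde g\equiv g\bmod\varpi$. Put $\tilde f=\lambda r_\xi+M\tilde g$, and write $\tilde f/r_\xi=\lambda+z^{m_w}\tilde U_w$ at $w\in\m$. At the points of $\Delta$ we impose the local conditions
$$
\tilde f\equiv0\bmod f\quad\text{at }x\notin\m,\qquad\qquad \tilde U_w\equiv U_w\bmod(U_w^*)^2\quad\text{at }w\in\m.
$$
In case (2), we remove $v$ from $E$ if necessary, put $U_\xi(z)=\xi^{m_v}U_v(\xi z)$, and at $v$ impose instead
$$
\begin{cases}
\tilde f\equiv\xi f\bmod zf&\text{if }m_v=0,\\
\tilde U_v\equiv U_\xi\bmod z&\text{if }m_v>0\text{ and }\lambda_0\neq0,\\
\tilde U_v\equiv U_\xi\bmod z(U_\xi^*)^2&\text{if }m_v>0\text{ and }\lambda_0=0.
\end{cases}
$$
These conditions prescribe $\tilde g$ on a relative divisor $\Delta'$ disjoint from $E$. By (a), its degree is at most $4\kappa+6\leq h$. Modulo $\varpi$ the conditions are satisfied by $g$, so a solution $\tilde g$ exists.

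For any solution, the divisors of $\tilde f$ and $f$ have equivalent germs outside $E$. At a point not in $\m$, either the germs are equal or they are simple points away from $\Sigma$. At a point of $\m$, they are empty if $\lambda_0\neq0$. If $\lambda_0=0$, we use Lemma~\ref{L:toug}, followed at $v$ in case (2) by the scaling $z\mapsto\xi z$. Note that $U_w^*$ is a unit at those $w\in\m\setminus E$ where we imposed no condition. In case (2), we also have $\mu b(\tilde f/\lambda)=b(f/\lambda)$.

There may be more than $h$ points in $E$, so we cannot impose a condition at each. Instead we filter $\cK$ on $\Spec\O$ by Lemma~\ref{L:wild}, and treat each graded piece separately. If not all $a_w$ vanish, write the argument of $\cL_\psi$ in \eqref{E:piece} as $\sigma^{-j}\Psi(\sigma,g,\xi)$, where $j$ is the largest $e/e_w$ with $a_w\neq0$. Let $E'$ be the set of $w$ with $a_w\neq0$ that attain this maximum. Since $p\mid m_w$, we have $d\log I(U_w)=d\log U_w(0)$. So at the closed point, the derivative of $\Psi$ in a direction $\dot g$ is a nonzero multiple of $\sum_{w\in E'}\alpha_w\dot g(w)$. By (b), it is nonzero for some $\dot g\in V_{h-1}(\O)$ vanishing on $\Delta'$. By Hensel's lemma, we can add a multiple of $\varpi\dot g$ to $\tilde g$ so that
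$$\Psi(\sigma,\tilde g,\xi)=\Psi(\sigma,g,\xi_0).$$
This preserves the earlier conditions.

The substitution $g\mapsto\tilde g$ is an automorphism of $\Spec\O$ over $T$, since it is the identity modulo $\varpi$. By Lemma~\ref{L:equiv} and the identities above, it carries the graded piece to a sheaf pulled back from the fiber over $\xi_0$. Such a sheaf is locally acyclic over $T$ \cite[Th.~finitude, 2.16]{SGA}. So $R\Phi\cK$ vanishes at our point.
\end{proof}

\subsection{Proof of Theorem~\ref{T:lef}}
We use induction on $\deg\m$. If $\m=\infty$, then $L^\circ(r,\m)=\Conf_n$ and there is nothing to prove. Otherwise write $\m=\m'+v$ with $\infty\in\m'$. Let $L'=L^\circ(r,\m')$, so that $L^\circ(r,\m)$ is a fiber of $b:L'\ra T_v$. Let $i$ be the largest degree for which $\cH=R^ib_!\cF$ is nonzero, and suppose that $i>2h-\kappa$.

We apply Proposition~\ref{P:lisse} with $\kappa+1$ in place of $\kappa$. By part (1), the sheaf $\cH$ is lisse. Let $\cG$ be the dual of an irreducible quotient of $\cH$. By the maximality of $i$, for $\mu\in k^\times$ we have
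\begin{equation}\label{E:leray}
H^{i+2}_c(L',\cF\otimes(\mu b)^*\cG)=H^2_c(T_v,\cH\otimes\mu^*\cG).
\end{equation}
This is nonzero for $\mu=1$, and hence for every $\mu$, by part (2) applied to $\m'$. So every $\mu^*\cG^\vee$ is a quotient of $\cH$, and these sheaves lie in finitely many isomorphism classes. Since $k^\times$ has no proper subgroup of finite index, we get $\mu^*\cG\simeq\cG$ for all $\mu$.

Consider the connected Galois cover of $\Gm$ cut out by $\cG$. Every $\mu$ lifts to it, so it is a curve with infinitely many automorphisms and at least two points at infinity. Hence it is isomorphic to $\Gm$, and $\cG$ is a Kummer sheaf. If $T_v=\A^1$, then $\cG$ is unramified at $0$ and so is trivial. If $T_v=\Gm$, then $b^*\cG\simeq\cG(f(v))$. In both cases $\cF\otimes b^*\cG$ satisfies the hypothesis of the theorem for $\m'$. Since $i+2>2(h+1)-\kappa$, the induction hypothesis says that \eqref{E:leray} vanishes for $\mu=1$. This is a contradiction. \qed

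\section{Proof of the main theorem}\label{S:proof}

\subsection{Cohomology in high degrees}
We return to the notation of Section~\ref{S:count}. Let $\mathfrak r$ be the sum of the places of $\m$ at which $f_0$ vanishes, and let $\m_1=\m-\mathfrak r$. If $v\in S$ occurs in $\m_1$, then $R_v=1$ on $L^\circ$. For $T\subset S$, let $\cL_T$ be the pullback of the quadratic Kummer sheaf by $\prod_{v\in T}R_v$.

\begin{proposition}\label{P:coh}
There are constants $C_4,\eta_2$ such that the following hold with $\Q_\ell$-coefficients, for $h\geq C_4$ and $i>2(1-\eta_2)h$.
\begin{enumerate}
\item For each $\omega\in\wedge^2A$, the trace map $H^i_c(X^\omega)\ra H^i_c(Y_k)$ is an isomorphism.
\item If $T$ contains a place not in $\m_1$, then $H^i_c(L^\circ_k,\cL_T)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $C_4$ large enough that each $X^\omega$ surjects onto $Y_k$. Both statements then say that $H^i_c(L^\circ_k,\cF)=0$ for a lisse sheaf $\cF$. In (1), $\cF$ is the direct image of the kernel of the trace for $X^\omega\ra Y_k$. It suffices to prove the vanishing with coefficients in $\Lambda$. The question is geometric, so we allow $f_0$ and $\m$ to be defined over $k$.

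First suppose that $\infty\in\m$, that $\infty\notin S$, and that $f_0$ is monic of degree $n$. Let $\Sigma$ be the union of $S$ and the support of $\m$. Let $\rho$ be the monic polynomial whose roots are the points of $\mathfrak r$, and put $n_1=n-\deg\mathfrak r$. Division by $\rho$ identifies $L_k^\circ$ with $L^\circ(f_0/\rho,\m_1)\subset\Conf_{n_1}$, and we have $h=n_1+1-\deg\m_1\leq n_1$.

The definitions of $X^\omega$, $Y$, $\cL_T$ and the Kummer twists make sense over all of $\Conf_{n_1}$. After lifting $\Sigma$, they make sense over the Witt vectors $W(k)$, and so does $\bar P$. Thus the sheaves are tame \cite[XIII, 2.3]{SGA1}, and their cohomology over $k$ is the same as over $\C$. For the latter, apply the comparison theorem for relative normal crossings compactifications on $P$, and take $S_{n_1}$-invariants, as in \cite[Propositions 7.7 and 7.8]{EVW}.

Let $X^+\ra Y^+$ be the covers obtained by omitting the square roots of the $R_v$. Restoring these roots replaces $\cF$ by a direct sum of Kummer twists of it. Over $\C$, declare the points of $S^+$ to be marked, those of $\mathfrak r$ ramified, and the other finite points of $\Sigma$ plain. Then $Y^+(\C)=\sX_0$.

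A point of $\sX_A$ gives a connected unramified $A$-cover of $C_f$. Since $|A|$ is odd, this cover is the pullback of $J_\phi\ra J$ along $x\mapsto x-\iota x$ for a unique $\phi$. The isomorphism is unique if we require $-1\in G$ to act as $(\iota,-1)$. The chosen points of the cover give lifts of the $P_s-\iota P_s$, and by adding them we get lifts of the $\delta_i$. This defines a surjective covering map $\sX_A\ra X^+(\C)$.

By Proposition~\ref{P:top}, the space $\sX_A$ has at most $|\wedge^2A|$ components, and every value of $\omega$ occurs. So each $X^{+,\omega}(\C)$ is the image of one $\sX_A^\gamma$. By transfer, both maps in
$$H_j(\sX_A^\gamma,\chi)\ra H_j(X^{+,\omega}(\C),\chi)\ra H_j(\sX_0,\chi)$$
are surjective. By Proposition~\ref{P:top}(1), they are therefore isomorphisms for $j\leq\eta_1n_1$ and all $\chi$. For $\cL_T$ we use Proposition~\ref{P:top}(2), since a twist at the points of $\m_1$ cannot cancel the monodromy at a point outside $\m_1$.

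By Poincar\'e duality, for large $h$ the hypothesis of Theorem~\ref{T:lef} holds with $\kappa=\lfloor\eta_3h\rfloor$, where $\eta_3=\min(\eta_1,1/24)$. So there is a constant $C_5$ such that, for all $h\geq0$,
\begin{equation}\label{E:van}
H^i_c(L_k^\circ,\cF)=0\quad\text{for }i>(2-\eta_3)h+C_5.
\end{equation}

In general, choose distinct points $x_1,\dots,x_h\in\P^1(k)$ outside $S$ and $\m$. At most one $f\in L$ vanishes at all of them. Stratify the rest of $L^\circ_k$ by the first $j$ with $f(x_j)\neq0$, and map the $j$th stratum to $\Gm$ by $f\mapsto f(x_j)$. Each nonempty fiber is a space $L^\circ$ for the modulus $\m+x_1+\dots+x_j$. After moving $x_j$ to $\infty$ and rescaling $f$, it is of the kind just treated. So \eqref{E:van} holds in general with $C_5+2$ in place of $C_5$, and we may take $\eta_2=\eta_3/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
The map $x\mapsto\Frob(x)-a$ has no fixed points on $X^\omega$ unless $(q-1)\omega=0$. When $(q-1)\omega=0$, it is the Frobenius of a form of $X^\omega$ over $\F_q$ that covers $Y$. We apply the Grothendieck-Lefschetz trace formula to this form and to $Y$. The terms of degree $i>2(1-\eta_2)h$ agree by Proposition~\ref{P:coh}(1). The eigenvalues in degree $i$ have absolute value at most $q^{i/2}$ \cite{Del}. So by Propositions~\ref{P:count} and~\ref{P:betti},
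\begin{equation}\label{E:num}
\Big|\,|A|^uM_\cE(A,a)-|(\wedge^2A)[q-1]|\,\Big|\leq\frac{(1+|\wedge^2A|)\,\beta q^{(1-\eta_2)h}}{\#Y(\F_q)}.
\end{equation}

It remains to bound the denominator from below. With $\chi_2$ the quadratic character of $\F_q$, we have
$$\#Y(\F_q)=\sum_{T\subset S}\ \sum_{f\in L^\circ(\F_q)}\ \prod_{v\in T}\chi_2(R_v(f)).$$
Each $T$ contained in the support of $\m_1$, including $T=\emptyset$, contributes $\#L^\circ(\F_q)$. The sheaf $\bigoplus_T\cL_T$ is a summand of the direct image of the constant sheaf on $Y_k$. So by Proposition~\ref{P:coh}(2), the other $T$ contribute at most $\beta q^{(1-\eta_2)h}$ in absolute value altogether.

For each $v\in S$ with $f_0(v)\neq0$, choose an $\F_q$-linear form in $f(v)$ that is nonzero at $f_0$. The product of these forms with the discriminant is a polynomial of degree $d\leq2n+|S|$ on $L(\F_q)\simeq\F_q^h$. It is nonzero at $f_0$, and it vanishes outside $L^\circ(\F_q)$. A nonzero polynomial function of degree at most $d$ on $\F_q^h$ is nonzero at no fewer than $q^{h-1-d/(q-1)}$ points, by the formula for the minimum distance of Reed-Muller codes \cite{KLP}. Since $q^{1/(q-1)}\leq2$, we obtain
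$$\#Y(\F_q)\geq2^{-2n-|S|}q^{h-1}-\beta q^{(1-\eta_2)h}.$$

Take $\eta=\eta_2/2$ and $C\geq1/\eta$, so that $q^{1-\eta_2h}\leq q^{-\eta h}$. If the second term above is at most half of the first, the theorem follows from \eqref{E:num} for $C$ large. Otherwise $2^{2n+|S|+1}\beta q^{-\eta h}\geq1$. In that case, for $C$ large, the right side in the theorem exceeds the trivial bound $|A|^{u+n}+|\wedge^2A|$ for the left side. \qed

\subsection{Corollaries}

\begin{proof}[Proof of Corollary~\ref{C:fixed}]
We may assume that $C\geq1$. There are finitely many places of each degree, so $\deg S\leq q^\alpha n$ implies $|S|\leq n$ for $n$ large. The error in Theorem~\ref{T:main} is then at most $(2C^2q^{\alpha\log C+\alpha-\eta\epsilon})^n$. Take $\alpha=\eta\epsilon/(3+\log C)$ and $q_0=(2C^2)^{1/\alpha}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:dist}]
By Theorem~\ref{T:main}, for each finite abelian $\ell$-group $A$ every $(A,a)$-moment tends to $|A|^{-u}$. Summing over $a$, the unpointed moments tend to $1$. So the underlying groups $B$ converge in distribution to $\mu_{CL}$ \cite[Proposition 8.3]{EVW}. The moments of $\mu_{CL}$ are also $1$, so each $|\Sur(B,A)|$ is uniformly integrable along the sequence. Hence the distributions of the pointed groups are tight, and every limit point $\nu$ has moments $|A|^{-u}$.

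We finish as in \cite[Lemma 1.2]{Wood}. Let $\mathbf A=(A,a)$ and $\mathbf B=(B,b)$ run over the isomorphism classes of pointed groups. The moment equations say that the vector with entries $|B|^u|\Aut(\mathbf B)|\nu(\mathbf B)$ is sent to $(1,1,\dots)$ by the matrix with entries
$$\frac{|A|^u|\Sur(\mathbf B,\mathbf A)|}{|B|^u|\Aut(\mathbf B)|}.$$
This matrix is nonnegative, with diagonal entries $1$ and row sums $\prod_{i\geq1}(1-\ell^{-i})^{-1}<2$. So any nonnegative solution is bounded by $1$, and there is at most one. The claimed limit has the same moments, so it equals $\nu$.
\end{proof}

\section{Limits of the heuristics}\label{S:sharp}

We now prove Proposition~\ref{P:sharp}. For (1), we show that a single supersingular curve can outweigh the rest of its residue class. The mechanism is the one that Ulmer \cite{Ulm} uses to produce large ranks.

Let $j$ be a multiple of $2(\ell-1)$, and put $Q=q^j$, $n=Q+1$ and $f_0=t^Q-t$. The group $\F_Q$ acts on $C_{f_0}$ by translation in $t$. Under this action $H^1(C_{f_0,k},\bar\F_\ell)$ is the direct sum of the lines $H^1_c(\A^1_k,\cL_\psi(by^2))$ for $b\in\F_Q^\times$. Frobenius permutes the lines as it permutes the $b$. Its $j$th power acts on the line indexed by $b$ as minus a quadratic Gauss sum over $\F_Q$. This is $q^{j/2}$ for half of the $b$ and $-q^{j/2}$ for the others, and $q^{j/2}\equiv1\bmod\ell$.

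All but $O(Q^{1/2})$ of the $b$ lie in orbits of length $j$. Each such orbit in the first half contributes a vector fixed by Frobenius. So the $\ell$-rank of $\Pic^0(C_{f_0})$ is at least $(\frac12-o(1))Q/j$, and
$$|\Sur(\Pic^0(C_{f_0}),\Z/\ell\Z)|\geq q^{(\log\ell-o(1))\,n/(2\log n)}.$$
Since $|\cE|\leq q^h$ and $\log\ell>1$, part (1) follows.

For (2), there are at most $q^{n+1}2^u\ell^n$ tuples $(f,w_1,\dots,w_u,\phi)$. This is less than $\ell^u$ when $u$ is a suitable constant multiple of $n\log q$, and then some $a\in A^u$ is never attained. Let $j$ be least with $q^j\geq n^3$. By the Weil bound, $(\frac12+o(1))q^j/j$ places of degree $j$ split in $K_{f_0}$. For large $n$ we can take $S^+$ to consist of $u$ of them, and then $\deg S^+=uj=O_q(n\log n)$. \qed

\end{document}
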